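\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\Ts}{\Theta^\sharp}
\newcommand{\Tb}{\overline\Theta}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theo}{THEOREM}[section]
\newtheorem{lem}[theo]{LEMMA}
\newtheorem{pro}[theo]{PROPOSITION}
\newtheorem{cor}[theo]{COROLLARY}
\newtheorem{rem}[theo]{REMARK}

\begin{document}
\title{The sharp exponent for uniqueness in the Boussinesq system with partial viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\it Abstract}
\smallbreak
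We consider a viscous incompressible fluid in $\R^N$, driven by the buoyancy of a temperature that is advected and does not diffuse. Danchin and Paicu proved uniqueness for initial temperatures in $L^2$ if $N=2$, and in $L^{N,\infty}$, for small data, if $N\geq3$. They also constructed solutions for lower Lebesgue exponents.

We prove that the exponent $N$ is optimal in every dimension $N\geq2$. There is a small, compactly supported temperature, belonging to $L^p$ for all $p<N$, from which a fluid at rest can evolve in uncountably many ways, without any external force. In particular, two-dimensional finite energy solutions are not unique below $L^2$. In dimension two we also extend the uniqueness theorem from $L^2$ to a class of Yudovich type.

\smallskip\noindent Keywords: {\it Boussinesq system, weak solutions, non-uniqueness, Rayleigh--Taylor instability.}

\section*{Introduction}

This paper deals with uniqueness for the Boussinesq system
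\begin{equation}\label{B}\tag{B}
\begin{cases}
\partial_t\theta+u\cdot\nabla\theta=0,\\
\partial_tu+u\cdot\nabla u-\nu\Delta u+\nabla\Pi=\theta\,e_N,\\
\dv u=0,
\end{cases}
\end{equation}
on $\R_+\times\R^N$, with $N\geq2$ and $\nu>0$. Here $u$ is the velocity, $\Pi$ the pressure and $\theta$ the temperature, which pushes the fluid in the vertical direction $e_N$.

In dimension two, smooth solutions are global by the works of D. Chae \cite{Chae} and of T. Hou and C. Li \cite{HL}. H. Abidi and T. Hmidi \cite{AH} treated rough data in Besov spaces. R. Danchin and M. Paicu \cite{DP1} then constructed global finite energy solutions in any dimension for $u_0\in L^2$ and $\theta_0\in L^p$, $\frac{2N}{N+2}<p\leq2$, and proved that they are unique if $N=p=2$. For $N\geq3$ they obtained a theorem of Fujita--Kato type, in which $(\theta_0,u_0)$ is small in the scaling invariant space $L^{N/3}\times L^{N,\infty}$ and has some additional regularity. In \cite{DP2} they reduced the additional assumption to $\theta_0\in L^{N,\infty}$, and they named general small scaling invariant data as the ideal setting. The exponent $N$ also appears for the Stokes--transport system, in which inertia is neglected. In $\R^3$, A. Mecherbet and F. Sueur \cite{MS} proved uniqueness for that system in $L^1\cap L^3$, and M. Inversi \cite{I} in a logarithmically larger class.

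To our knowledge, uniqueness for \eqref{B} with $\theta_0\in L^p$, $p<N$, has remained open, even for $u_0=0$. Convex integration produces non-unique solutions of related systems, outside the Leray class \cite{LTZ}. The non-unique Leray solutions of the three-dimensional Navier--Stokes equations in \cite{ABC,HQSZ2} come from a singular force or from a singular initial velocity. We prove two results:
\begin{itemize}
\item in every dimension, uniqueness fails for $u_0=0$ and a small temperature that belongs to all the spaces $L^p$ with $p<N$;
\item in dimension two, uniqueness holds slightly beyond $L^2$, for instance for singularities of size $|x|^{-1}\log\log(1/|x|)$.
\end{itemize}

The first proof follows the general scheme used for the two-dimensional Euler equations by H. Choi \cite{Choi} and by T. Hou, X. Qin, P. Song and W. Zhang \cite{HQSZ}; see also M. Coiculescu \cite{Co}. One superposes unstable blocks at decreasing scales and tunes them by a topological argument so that they stay near equilibrium. One then shows that a change in the smallest block destabilizes all the others in turn.

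Two features of \eqref{B} call for different arguments. First, the hydrostatic equilibria $\theta=\theta(x_N)$ are not localized. Our blocks are therefore long thin layers, which are only approximately steady and have a large number of unstable modes. Second, a Rayleigh--Taylor layer cannot be followed once it has become unstable, whereas the four-vortex blocks of \cite{Choi,HQSZ} leave equilibrium along an explicit orbit. We use the fact that a layer is seen from far away only through the moment $\int\theta\,x_N\,dx$, which is the opposite of its potential energy. This moment is essentially increasing, whatever the layer does. The monotonicity of the potential energy was used by A. Kiselev, J. Park and Y. Yao \cite{KPY} to prove growth of smooth solutions.

\medbreak
The results are stated in Section 1. Section 2 contains the tools related to the Stokes operator, and Section 3 the estimates for a single layer. Non-uniqueness is proved in Section 4 and uniqueness in Section 5. Section 6 gathers some further remarks, and a spectral lemma is proved in the appendix.

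\section{Main results}

Smooth decaying solutions of \eqref{B} obey the identities
\begin{equation}\label{ident}
\|\theta(t)\|_{L^p}=\|\theta_0\|_{L^p},\qquad
\|u(t)\|_{L^2}^2+2\nu\int_0^t\|\nabla u\|_{L^2}^2=\|u_0\|_{L^2}^2+2\int_0^t\!\!\int\theta\,u_N .
\end{equation}
By a \emph{finite energy solution} we mean a distributional solution with $u\in L^\infty_{loc}(\R_+;L^2)\cap L^2_{loc}(\R_+;H^1)$; the class of $\theta$ is given in each statement. Our main theorem shows that neither \eqref{ident} nor the boundedness of the velocity singles out one solution.

\begin{theo}\label{th:non}
Let $N\geq2$, $\nu>0$, $1\leq p_0<N$ and $\eta>0$. There is a function $\theta_0$, supported in the unit ball and smooth away from the origin, with
$$\theta_0\in\bigcap_{1\leq p<N}L^p(\R^N)\qquad\text{and}\qquad\|\theta_0\|_{L^{p_0}}\leq\eta,$$
such that \eqref{B} with data $(\theta_0,0)$ has uncountably many global finite energy solutions with $\theta\in L^\infty(\R_+;L^p)$ for all $p<N$. Moreover:
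\begin{itemize}
\item on $[0,1/\nu]$ these solutions are pairwise distinct, satisfy \eqref{ident}, and have $u\in L^\infty(0,1/\nu;W^{1,q})$ for all $2\leq q<\infty$;
\item two of them differ on every interval $[0,t]$, $t>0$;
\item if $N\geq3$, they satisfy $\|u\|_{L^\infty(\R_+;L^{N,\infty})}\leq C_N\nu^{-1}\|\theta_0\|_{L^{N/3}}$.
\end{itemize}
\end{theo}

Together with \cite[Theorem 1.2]{DP1}, this decides uniqueness in the whole range of the two-dimensional existence theorem of \cite{DP1}.

\begin{cor}
Let $N=2$ and $1<p\leq2$. Finite energy solutions with $\theta\in L^\infty(\R_+;L^p)$ are unique for all data in $L^p\times L^2$ if and only if $p=2$.
\end{cor}

\begin{rem}
For $N\geq3$, take $p_0=N/3$. The theorem shows that small solutions in $L^\infty(\R_+;L^{N/3}\times L^{N,\infty})$ are not unique, and that no additional assumption $\theta_0\in L^p$ with $p<N$ restores uniqueness. The exponent in the assumption $\theta_0\in L^{N,\infty}$ of \cite{DP2} is therefore optimal.
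\end{rem}

Let us explain the role of the exponent $N$, taking $\nu=1$. At small scales inertia is negligible. An unstably stratified layer of thickness $\ell$ and temperature $\gamma/\ell$ then amplifies perturbations at a rate of order $\gamma$. Its $L^p$ norm is $\gamma\ell^{N/p-1}$, up to a power of its aspect ratio. If $p<N$, we can thus nest infinitely many layers whose rates tend to infinity very fast. A perturbation can then travel from infinitely small scales to a fixed scale in finite time.

\smallbreak
In the positive direction, a logarithmic improvement is possible. We denote by $\theta_0^*$ the decreasing rearrangement of $|\theta_0|$.

\begin{theo}\label{th:uni}
Let $N=2$. Let $\Psi:[0,\infty)\to[1,\infty)$ be nondecreasing, with $\Psi(2q)\leq C\Psi(q)$ and $\int_1^\infty\frac{dq}{q\Psi(q)}=\infty$. Let $u_0\in L^2$ be divergence free and let $\theta_0\in L^{3/2}+L^2$ satisfy
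\begin{equation}\label{yud}
\theta_0^*(s)\leq Cs^{-1/2}\,\Psi(\log(1/s))\qquad\text{for }0<s<1 .
\end{equation}
Then \eqref{B} has exactly one global finite energy solution with $\theta\in L^\infty_{loc}(\R_+;L^{3/2}+L^2)$.
\end{theo}

Every $\theta_0\in L^2$ satisfies \eqref{yud} with $\Psi=1$. The choice $\Psi(q)=\log(e+q)$ allows the singularities mentioned in the introduction.

\medbreak\noindent{\bf Notation.}
Replacing $(\theta,u)$ by $(\nu^{-2}\theta,\nu^{-1}u)(t/\nu,x)$, we assume that $\nu=1$. We write $\|\cdot\|_p$ for the $L^p$ norm and $\cP$ for the Leray projector. The proof of Theorem \ref{th:non} uses a large integer $Q$, depending only on $N$, and the numbers
$$\Lambda=(N+1)Q,\qquad\kappa=\frac1{16\Lambda}.$$
The layers are indexed by integers $n\geq n_0$, and $n_0$ is chosen last, as large as needed. Constants $C,c>0$ may depend on $N$, $Q$ and the fixed profiles, but not on $n$, $n_0$ or the number of layers. In contrast, \emph{an exponent written $O(1)$ is bounded in terms of $N$ alone}. We take $Q$ large compared with the finitely many such exponents that occur. Finally, $\omega(\tau)=1+\tau^{-1/2}$.

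\section{Symmetries and the Stokes operator}

Write $x=(x',z)\in\R^{N-1}\times\R$. A function is called \emph{symmetric} if it is even in $x'$ and odd in $z$. A vector field $v=(v',v_N)$ is called symmetric if $v_N$ is symmetric and $v'$ is odd in $x'$ and even in $z$. Such a field satisfies $v(-x)=-v(x)$ and $v_N(x',0)=0$, and $\nabla v(0)$ is block diagonal. Smooth solutions of \eqref{B} keep these symmetries.

Let $\cH$ be the Hilbert space of symmetric divergence free fields with $\nabla v\in L^2$, with norm $\|v\|=\|\nabla v\|_2$. For a symmetric force $F$, the Stokes velocity $\cS F\in\cH$ is defined by $\langle\cS F,v\rangle=\int F\cdot v$ for all $v\in\cH$. We set
$$\cK\theta=\cS(\theta e_N),\qquad E(\theta)=\int z\,\theta\,dx,\qquad I(\theta)=\sup_x\int|x-y|^{1-N}|\theta(y)|\,dy .$$
Let $\theta$ be symmetric, bounded and compactly supported. Then $\cK\theta=K\star\theta$, where $K$ is the last column of the Oseen tensor. We have $|\nabla^jK(x)|\leq C|x|^{2-N-j}$ for $j\geq1$, and
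\begin{equation}\label{Kdiff}
|K(x)-K(y)|\leq C|x-y|\bigl(|x|^{1-N}+|y|^{1-N}\bigr).
\end{equation}
Since $\cK\theta(0)=0$, the usual potential estimates give
\begin{equation}\label{pot}
\|\nabla\cK\theta\|_\infty\leq CI(\theta)\leq C\|\theta\|_1^{1/N}\|\theta\|_\infty^{1-1/N},\qquad
|\cK\theta(x)|\leq C|x|^{1/2}\|\theta\|_{2N/3}.
\end{equation}
Let $W=-\partial_zK$. If $\theta$ is supported in $B(0,R)$, then Taylor's formula and the identities $\int\theta=\int x'\theta=0$ give, for $|x|\geq2R$,
\begin{equation}\label{far}
|\cK\theta|+|x|\,|\nabla\cK\theta|\leq CR\|\theta\|_1|x|^{1-N},\qquad
|\cK\theta-E(\theta)W|\leq CR^2\|\theta\|_1|x|^{-N}.
\end{equation}

The next lemma says that inertia only adds a Lipschitz field to $\cK\theta$.

\begin{lem}\label{l:inertia}
There is $c_0>0$ with the following property. Let $\theta_0\in C_c^\infty$ be symmetric, with $\|\theta_0\|_1+\|\theta_0\|_{4N/5}\leq c_0$. Then the smooth solution of \eqref{B} with data $(\theta_0,0)$ is global, and for $0<t\leq1$,
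$$\|u\|_\infty+\|\nabla u\|_{2N}\leq1,\qquad u=\cK\theta+r\quad\text{with}\quad\|\nabla r(t)\|_\infty\leq t^{-1/2}.$$
\end{lem}

\begin{proof}
Global existence follows from \cite{Chae,HL} if $N=2$. If $N\geq3$ it follows from \cite[Theorem 1.4]{DP1}, which applies because $\|\theta_0\|_{N/3}$ is small, and which also gives
\begin{equation}\label{lorentz}
\|u\|_{L^\infty(\R_+;L^{N,\infty})}\leq C_N\|\theta_0\|_{N/3}.
\end{equation}
Let $Y(t)=\sup_{[0,t]}(\|u\|_\infty+\|\nabla u\|_{2N})$. For $t\leq1$, Duhamel's formula and the heat kernel bounds give
$$Y(t)\leq C\int_0^1\bigl(s^{-7/8}c_0+s^{-1/2}Y(t)^2\bigr)\,ds .$$
Hence $Y(1)\leq Cc_0$. Since $\cP(\theta e_N)=-\Delta\cK\theta$, an integration by parts in time yields
$$r(t)=-e^{t\Delta}\cK\theta_0+\int_0^te^{(t-s)\Delta}\bigl(\cK\dv(u\theta)-\cP(u\cdot\nabla u)\bigr)\,ds .$$
The operator $\nabla\cK$ maps $L^{4N/5}$ to $L^{4N}$, and $\nabla\cK\dv$ is bounded on $L^{4N/5}$. Therefore
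$$\|\nabla r(t)\|_\infty\leq Cc_0t^{-1/8}+Cc_0^2\int_0^t(s^{-5/8}+s^{-3/4})\,ds\leq t^{-1/2}.\qedhere$$
\end{proof}

\section{Some estimates for a single layer}

In this section the variables are $\tau$ and $y=(y',z)$. The layer has thickness of order $1$ and width $n$. Time runs over $[0,T]$, where $1\leq T\leq\log^5n$.

\subsection{The linearized operator}

Fix an even function $\chi\in C_c^\infty(B(0,1))$ on $\R^{N-1}$, with $0\leq\chi\leq1$ and $\chi(0)=1$. Given an odd profile $f\in C_c^\infty(\{1<|z|<H\})$, put $b=-f'$ and
$$\Tb=\chi(y'/n)f(z),\qquad b_n=\chi(y'/n)b(z),\qquad\rho(y)=\bigl(|y'|^2/n^2+z^2/H^2\bigr)^{1/2}.$$
We use the three sets
$$\Omega_n^0=\{|y'|\leq n,\ 1\leq|z|\leq H\}\ \subset\ \Omega_n=\{|y'|\leq2n,\ \tfrac12\leq|z|\leq2H\}\ \subset\ \cB=\{\rho\leq5\}.$$
For $v\in\cH$ and for symmetric $\vartheta$ supported in $\{|z|\leq5H\}$, we have
\begin{equation}\label{trace}
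\|v_N\|_{L^2(|z|\leq5H)}+n^{-1/2}\|v'\|_{L^2(\cB)}\leq C\|v\|,\qquad\|\cK\vartheta\|\leq C\|\vartheta\|_2 .
\end{equation}
The bound on $v_N$ holds because $v_N(y',0)=0$, and the bound on $\cK\vartheta$ is its dual. To bound $v'$, note that $v$ has mean zero on the cylinder $\{|y'|\leq5n,\ |z|\leq n\}$. Its $L^2$ norm there is thus at most $Cn\|v\|$, and the trace inequality bounds its squared $L^2$ norm on each horizontal section by $Cn\|v\|^2$. Note also that $\|W\|_{L^2(1/2\leq|z|\leq2H)}\leq C$.

The linearized operator, and the source term produced by a dipole at the origin, are
$$Av=\cK(b_nv_N),\qquad\Phi=\cK(b_nW_N).$$
Since $\langle Av,\wt v\rangle=\int b_nv_N\wt v_N$, the operator $A$ is self-adjoint and compact on $\cH$. Moreover $\|\Phi\|\leq C$. The following lemma, proved in the appendix, says that the dipole excites modes whose growth rate is almost maximal. We fix the profile that it provides.

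\begin{lem}\label{l:profile}
One can choose $H$ and $f$ so that $\int zf\,dz=0$ and, for all large $n$,
$$A\leq1+\kappa\qquad\text{and}\qquad\|{\bf 1}_{(1-\kappa,\infty)}(A)\Phi\|\geq c .$$
\end{lem}

We shall linearize twice, by means of the next statement.

\begin{lem}\label{l:lin}
Let $\Theta,\vartheta,h$ be symmetric and supported in $\Omega_n$, let $U$ be symmetric and divergence free, and let $v=\cK\vartheta$. Assume that
$$\partial_\tau\vartheta+U\cdot\nabla\vartheta=-v\cdot\nabla\Theta+h,\qquad\|\nabla\Theta+b_ne_N\|_\infty\leq n^{-3/4},\qquad\|U\|_{L^\infty(\Omega_n)}\leq n^{-1/4}\omega .$$
Then
$$\frac d{d\tau}\|\vartheta\|_2\leq C\|v\|+\|h\|_2,\qquad\|\partial_\tau v-Av-\cK h\|\leq Cn^{-1/4}\omega\|\vartheta\|_2 .$$
\end{lem}

\begin{proof}
By \eqref{trace}, $\|v\cdot\nabla\Theta+b_nv_N\|_2\leq Cn^{-1/4}\|v\|$. The first inequality is then the $L^2$ estimate for the transport equation. For the second one, apply $\cK$ to the equation, and use \eqref{trace} and $\|\cK\dv(U\vartheta)\|\leq\|U\vartheta\|_2$.
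\end{proof}

\subsection{Slowly varying approximate solutions}

We measure slow horizontal variation by the norms
$$|\phi|_k=\max_{|\alpha|+j\leq k}n^{|\alpha|}\|\partial_{y'}^\alpha\partial_z^j\phi\|_\infty .$$
In this subsection and the next one, constants may depend on $k$.

\begin{lem}\label{l:slow}
Let $\theta$ and $\phi$ be smooth, symmetric and supported in $\cB$. Then
\begin{equation}\label{slow1}
|\cS(\theta\nabla\phi)|_k\leq C|\theta|_{k+N}|\phi|_{k+N+1},\qquad|\cK\theta|_k\leq C|\theta|_{k+N},\qquad|\cK\Tb|_k\leq C/n .
\end{equation}
If $V$ is symmetric and divergence free, and $\psi$ is any function supported in $\cB$, then
\begin{equation}\label{slow2}
|V\cdot\nabla\psi|_k+|V_N\psi|_k\leq Cn^{-1}|V|_{k+1}|\psi|_{k+1}.
\end{equation}
\end{lem}

\begin{proof}
Normalize $|\theta|_{k+N}=|\phi|_{k+N+1}=1$ and take Fourier transforms in the variables $(y'/n,z)$, with dual variables $(\eta,\zeta)$. We have $\theta\nabla\phi=(n^{-1}F_1,F_2)$, where $F_1$ and $F_2$ are bounded in $C^{k+N}$ and supported in a fixed compact set. Since $F_1$ is odd in $y'$ and $F_2$ is odd in $z$,
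$$|\widehat F_1|\leq C|\eta|\langle\eta,\zeta\rangle^{-k-N},\qquad|\widehat F_2|\leq C|\zeta|\langle\eta,\zeta\rangle^{-k-N}.$$
The true frequency is $\xi=(\eta/n,\zeta)$, and $|\cP(\xi)e_N|=|\xi'|/|\xi|$. The transform of $\cS(\theta\nabla\phi)$ is therefore bounded by
$$\frac1{n|\xi|^2}\Bigl(|\widehat F_1|+\frac{|\eta|}{|\xi|}|\widehat F_2|\Bigr)\leq C\,\frac{|\eta|/n}{|\eta|^2/n^2+\zeta^2}\,\langle\eta,\zeta\rangle^{-k-N}.$$
The fraction on the right has integral $\pi$ in $\zeta$, and the first bound follows. The second bound is the case $F_1=0$, $F_2=\theta$. For $\theta=\Tb$ we have $\widehat f(\zeta)=O(|\zeta|^3)$, so the left side is at most $n^{-1}$ times a fixed rapidly decreasing function. This gives the third bound. Finally, \eqref{slow2} follows from $V_N=-\int_0^z\dv_{y'}V'$.
\end{proof}

The larger layers will act on our layer through a linear strain. Let $S(\tau)$ be a continuous family of block diagonal matrices with zero trace. Define
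$$\Theta^{(0)}=\Tb,\qquad\Theta^{(j+1)}=\Tb-\int_0^\tau(\cK\Theta^{(j)}+Sy)\cdot\nabla\Theta^{(j)}\,ds,$$
$$\Ts=\Theta^{(Q+1)},\qquad U^\sharp=\cK\Ts+Sy,\qquad\cR=\partial_\tau\Ts+U^\sharp\cdot\nabla\Ts .$$
The functions $\Ts$ and $\cR$ are symmetric, are supported in $\Omega_n^0$, and depend continuously on $S$.

\begin{lem}\label{l:app}
As long as $|S|\leq n^{-2}$, we have
$$|\Ts-\Tb|_k+|\cK\Ts|_k\leq C/n,\qquad|\nabla\cK\Ts(0)|\leq Cn^{-2},\qquad\|\cR\|_\infty\leq n^{-Q}.$$
\end{lem}

\begin{proof}
Since $S$ is block diagonal, $|Sy\cdot\nabla\psi|_k\leq Cn^{-2}|\psi|_{k+1}$ for $\psi$ supported in $\cB$. Lemma \ref{l:slow} and induction on $j$ then give, for every $k$,
$$|\Theta^{(j)}-\Tb|_k\leq CTn^{-2},\qquad|\cK\Theta^{(j)}|_k\leq C/n,\qquad|\partial_\tau(\Theta^{(j+1)}-\Theta^{(j)})|_k\leq Cn^{-2}(T/n)^j .$$
As $\cR=\partial_\tau(\Theta^{(Q+1)}-\Theta^{(Q+2)})$, this proves the first and third bounds. The matrix $\nabla\cK\Ts(0)$ is block diagonal with zero trace. Its entries are thus determined by horizontal derivatives, which are $O(n^{-2})$.
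\end{proof}

\subsection{Release of potential energy}

The next estimate is the key point of the paper. A layer that has once moved away from $\Ts$ keeps a larger value of $E$ afterwards. No smallness of the deviation is required.

\begin{pro}\label{p:energy}
Assume that $|S|\leq n^{-2}$. Let $\Theta$ be smooth and symmetric, and transported by a divergence free field $\cK\Theta+Sy+w$. Assume that $\Theta(0)$ is supported in $\Omega_n^0$ and bounded by $C$. Let $\vartheta=\Theta-\Ts$ and $\tau\leq T$, and suppose that
$$\varepsilon:=n^{-Q}+\|\vartheta(0)\|_2+\int_0^\tau\|w\|_{L^\infty(\cB\,\cup\,\supp\Theta)}\,ds\leq1 .$$
Then
$$E(\vartheta(\tau))\geq n^{-1}\sup_{[0,\tau]}\|\vartheta\|_2^2-n^{O(1)}\varepsilon .$$
\end{pro}

\begin{proof}
Let $v=\cK\vartheta$, so that $\Theta$ is transported by $U=U^\sharp+v+w$. Put
$$\cD=\int_0^\tau\|v\|^2\,ds,\qquad q=T\cD+n^{2N}\varepsilon .$$
By \eqref{trace}, $\|v\cdot\nabla\psi\|_2\leq C|\psi|_1\|v\|$ whenever $\nabla\psi$ is supported in $\cB$. The set $\cB\cup\supp\Theta$ has measure at most $Cn^{N-1}$. All the estimates below hold on $[0,\tau]$.

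\smallbreak\noindent 1. \underline{The $L^2$ norm.}
We have $\partial_s\vartheta+U\cdot\nabla\vartheta=-(v+w)\cdot\nabla\Ts-\cR$. Hence $\|\vartheta\|_2\leq C\sqrt{T\cD}+n^N\varepsilon$, and
\begin{equation}\label{e1}
\sup_{[0,\tau]}\|\vartheta\|_2^2+\int_0^\tau\|\vartheta\|_2\|v\|\,ds\leq Cq .
\end{equation}

\smallbreak\noindent 2. \underline{The mass that leaves the layer.}
Let $\psi_0$ be smooth and nondecreasing, equal to $0$ on $(-\infty,2]$ and to $1$ on $[3,\infty)$. Let $\psi=\psi_0(\rho-s/T)$. Since $|U^\sharp|\leq C/n$ on $\cB$, we have $\partial_s\psi+U^\sharp\cdot\nabla\psi\leq0$. Moreover $\Theta=\vartheta$ on the support of $\psi$, and $\Theta\psi=0$ at time $0$. Thus
$\frac d{ds}\int|\Theta|\psi\leq\int|\vartheta|\,|(v+w)\cdot\nabla\psi|$,
and \eqref{e1} gives
\begin{equation}\label{e2}
\int_{\rho\geq4}|\vartheta|\leq Cq .
\end{equation}

\smallbreak\noindent 3. \underline{Slowly varying test functions.}
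Let $m_k$ be the supremum of $|\int\vartheta(s)\phi|$ over $s\leq\tau$ and over the symmetric $\phi$ supported in $\cB$ with $|\phi|_k\leq1$. For such $\phi$, let $V=\cS(\Ts\nabla\phi)$. Then $\int\Ts v\cdot\nabla\phi=\langle V,v\rangle=\int\vartheta V_N$, so that
\begin{equation}\label{e3}
\frac d{ds}\int\vartheta\phi=\int\vartheta\,(U^\sharp\cdot\nabla\phi+V_N)+\int\vartheta\,v\cdot\nabla\phi+\int\Theta\,w\cdot\nabla\phi-\int\cR\phi .
\end{equation}
Let $\psi_1=1-\psi_0(\rho-2)$, which is supported in $\cB$ and equals $1$ for $\rho\leq4$. If $k\geq N+2$, Lemma \ref{l:slow} gives
$$\|V\|_\infty\leq C,\qquad|U^\sharp\cdot\nabla\phi+\psi_1V_N|_{k-N-2}\leq C/n .$$
We bound the contribution of $(1-\psi_1)V_N$ by \eqref{e2}, and the quadratic term by \eqref{e1}. This yields
$$m_k\leq CT\bigl(n^{-1}m_{k-N-2}+q\bigr).$$
Since $m_0\leq n^N$ and $q\geq n^{2N-Q}$, iterating $Q+1$ times gives $m_k\leq CTq$ for $k=(Q+1)(N+2)$. Splitting again with $\psi_1$, and using $|\cK\Ts|_k\leq C/n$, we obtain
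\begin{equation}\label{e4}
\Bigl|\int\vartheta\,(\cK\Ts)_N\Bigr|\leq Cn^{-1}Tq .
\end{equation}

\smallbreak\noindent 4. \underline{Conclusion.}
Identity \eqref{e3} also holds for $\phi=z$, and then reads
$$\frac d{ds}E(\vartheta)=\|v\|^2+S_{NN}E(\vartheta)+2\int\vartheta\,(\cK\Ts)_N+\int\Theta\,w_N-\int z\cR .$$
As $T|S_{NN}|$ is small, \eqref{e4} gives
$$E(\vartheta(\tau))\geq\tfrac12\cD-Cn^{-1}T^2q-n^{O(1)}\varepsilon\geq\tfrac14\cD-n^{O(1)}\varepsilon .$$
The result now follows from \eqref{e1}.
\end{proof}

\section{Non-uniqueness}

This section contains the proof of Theorem \ref{th:non}.

\subsection{The layers and their interactions}

The thickness, the growth rate and the amplification time of the layer $n$ are
$$\ell_n=(n!)^{-Q},\qquad\gamma_n=\prod_{k=3}^n\log^3k,\qquad t_n=\frac{\Lambda\log n}{\gamma_n}.$$
We also set
$$\tau_n=\gamma_nt_n=\Lambda\log n,\qquad T_n=\gamma_nt_{n-1}\leq\log^5n,\qquad\mu=\mu_n=\frac{\gamma_{n+1}}{\gamma_n}\Bigl(\frac{\ell_{n+1}}{\ell_n}\Bigr)^N .$$
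Note that $n^{-NQ}\leq\mu\leq n^{1-NQ}$ and that $t_{n_0-1}\leq1$. Section 3 will be applied with $T=T_n$.

We take $u_0=0$, and for $\theta_0$ a finite sum $\sum_{n\geq n_0}\gamma_n\ell_n^{-1}\Theta_n^0(x/\ell_n)$. Each $\Theta_n^0$ is smooth, symmetric, supported in $\Omega_n^0$ and bounded by $C$. The $L^p$ norm of the term of index $n$ is at most
\begin{equation}\label{Lp}
C\gamma_n\,\ell_n^{N/p-1}\,n^{(N-1)/p}.
\end{equation}
This is summable for every $p<N$, because $\log\gamma_n=O(n\log\log n)$. So Lemma \ref{l:inertia} applies if $n_0$ is large. The \emph{layer $n$} is the function obtained by transporting the term of index $n$ with the velocity $u$.

In the \emph{units of level $n$}, the variables are $\tau=\gamma_nt$ and $y=x/\ell_n$, temperatures are multiplied by $\ell_n/\gamma_n$, and velocities by $1/(\gamma_n\ell_n)$. This change of units commutes with $\cK$. In these units we denote by $\Theta_n$ the layer $n$, by $\Theta_{<n}$ the sum of the larger layers, and by $\Theta_{>n}$ the sum of the smaller ones. The velocity becomes
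\begin{equation}\label{U}
U=\cK\Theta_{<n}+\cK\Theta_n+\cK\Theta_{>n}+r_n,\qquad\|\nabla r_n\|_\infty\leq(\gamma_n\tau)^{-1/2}\leq n^{-2NQ}\omega,
\end{equation}
with $r_n(0)=0$. Each $\Theta_m$ is always written in its own units, and different levels are compared at the same time $t$. We say that the layer $m$ is \emph{in place} if $\supp\Theta_m\subset\Omega_m$.

\begin{lem}\label{l:inter}
In the units of level $n$, the following holds for $\tau\leq T_n$.
\begin{enumerate}
\item[(i)] If the layers $m<n$ are in place, then $I(\Theta_{<n})\leq C\log^{-2}n$, and $|\nabla^2\cK\Theta_{<n}|\leq Cn^{-Q}$ for $|y|\leq n^Q/4$.
\item[(ii)] For all $y$, $|\cK\Theta_{>n}(y)|\leq n^{2-Q/2}|y|^{1/2}$.
\item[(iii)] If $\int_0^\tau\|\nabla\cK(\Theta_{<n}+\Theta_n)\|_\infty\leq1$, then $\Theta_{>n}(\tau)$ is supported in $B(0,n^{5-Q})$, and for $|y|\geq1/4$,
$$|\cK\Theta_{>n}|+|y|\,|\nabla\cK\Theta_{>n}|\leq n^{O(1)}\mu|y|^{1-N},\qquad|\cK\Theta_{>n}-\mu E(\Theta_{n+1})W|\leq n^{-Q+O(1)}\mu .$$
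\end{enumerate}
\end{lem}

\begin{proof}
We have $\int_{\Omega_m}|x-y|^{1-N}dy\leq C\log m$ for all $x$, and $\int_{\Omega_m}|x-y|^{-N}dy\leq C$ for $|x|\leq1/4$. Passing to the units of level $n$ multiplies these quantities by $\gamma_m/\gamma_n$ and by $\gamma_m\ell_n/(\gamma_n\ell_m)$. Summing over $m<n$ gives (i).

In the units of level $n$, the layer $m$ has $L^p$ norm at most $C(\gamma_m/\gamma_n)(\ell_m/\ell_n)^{N/p-1}m^{(N-1)/p}$. With $p=2N/3$, \eqref{pot} gives (ii).

A particle of $\Theta_{>n}$ starts in $B(0,Cn^{1-Q})$. It satisfies $|\dot y|\leq\lambda|y|+n^{2-Q/2}|y|^{1/2}$, with $\int_0^\tau\lambda\leq2$. Hence $|y|^{1/2}\leq CT_nn^{2-Q/2}$, which is the bound on the support. Next, $\|\Theta_{>n}\|_1\leq n^{N-(N-1)Q}$. The layers $m\geq n+2$ have total mass at most $n^{N-2(N-1)Q}$, so they contribute at most $n^{-(2N-1)Q+O(1)}\leq n^{-Q+O(1)}\mu$ to $E(\Theta_{>n})$. The layer $n+1$ contributes $\mu E(\Theta_{n+1})$. We conclude by \eqref{far}.
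\end{proof}

We also record a consequence of \eqref{pot}. If $\vartheta$ is bounded by $C$ and its support has measure at most $Cn^{N-1}$, then
\begin{equation}\label{interp}
\|\vartheta\|_2\leq n^{-Q/8}\quad\Longrightarrow\quad\|\nabla\cK\vartheta\|_\infty\leq n^{-4}.
\end{equation}

\subsection{The reference solution}

Let $S_n=\nabla\cK\Theta_{<n}(0)$, and let $\Ts_n$ be the approximate solution of Section 3.2 associated with $S_n$. We now tune the data so that each layer stays close to $\Ts_n$ during the whole amplification time of the next larger layer.

\begin{pro}\label{p:ref}
Let $M\geq n_0$. There are data $\Theta_n^0$, $n_0\leq n\leq M$, with the following properties. Each $\Theta_n^0$ lies in a bounded subset of a finite dimensional space of smooth functions, and this subset does not depend on $M$. For $\tau\leq T_n$, the layer $n$ is in place and, in the units of level $n$,
\begin{gather}
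|S_n|\leq n^{-2},\qquad\|\nabla\cK\Theta_{<n}\|_\infty+\|\nabla\cK\Theta_n\|_\infty\leq C/n,\label{ref1}\\
\|U\|_{W^{1,\infty}(\Omega_n)}\leq C\omega/n,\qquad\|\nabla\Theta_n+b_ne_N\|_\infty\leq n^{-3/4},\label{ref2}\\
\|\Theta_n-\Ts_n\|_2\leq n^{-Q+O(1)}.\label{ref3}
\end{gather}
The bounds \eqref{ref1} also hold for $n=M+1$, with $\Theta_{M+1}=0$.
\end{pro}

\begin{proof}
1. \underline{The parameters.}
Let $P_n$ be the spectral projector of $A$ on $(1/T_n,\infty)$. It has finite rank. Let $\zeta_n=n^{\sigma-Q}$, where $\sigma$ depends only on $N$ and is fixed in step 3. For $a_n\in P_n\cH$ with $\|a_n\|\leq3T_n\zeta_n$, we set
$$\Theta_n^0=\Tb+b_n(A^{-1}a_n)_N .$$
By \eqref{trace} and elliptic regularity, $\|b_n(\cK\vartheta)_N\|_{H^{k+1}}\leq C\|\vartheta\|_{H^k}$ for symmetric $\vartheta$ supported in $\Omega_n$. Writing $A^{-1}a_n=A^{N+2}A^{-N-3}a_n$, we deduce that
\begin{equation}\label{data}
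\|\Theta_n^0-\Tb\|_{L^2\cap W^{1,\infty}}\leq C\|\Theta_n^0-\Tb\|_{H^{N+2}}\leq CT_n^{N+4}\zeta_n .
\end{equation}
The same argument shows that $\Theta_n^0$ is smooth.

\smallbreak\noindent 2. \underline{A fixed point.}
Consider the solution with these data, and put
$$\vartheta_n=\Theta_n-\Ts_n,\qquad v_n=\cK\vartheta_n,\qquad G_n=\partial_\tau v_n-Av_n .$$
Then $v_n(0)=a_n$. Smooth solutions depend continuously on their data, so $G_n\in C([0,T_n];\cH)$ depends continuously on $a=(a_{n_0},\dots,a_M)$. Let $G_n^\circ(\tau)$ be the radial projection of $G_n(\tau)$ on the ball of radius $\zeta_n\omega(\tau)$ in $\cH$. The truncated Lyapunov--Perron map
$$a\longmapsto\Bigl(-\int_0^{T_n}e^{-sA}P_nG_n^\circ(s)\,ds\Bigr)_{n_0\leq n\leq M}$$
is continuous from our product of balls to itself. We choose for $a$ a fixed point, which exists by Brouwer's theorem. If $\|G_n\|\leq\zeta_n\omega$ on $(0,\tau]$, with $\tau\leq T_n$, then
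\begin{equation}\label{LP}
v_n(\tau)=\int_0^\tau e^{(\tau-s)A}(1-P_n)G_n\,ds-\int_\tau^{T_n}e^{(\tau-s)A}P_nG_n^\circ\,ds,\quad\text{so}\quad\|v_n(\tau)\|\leq CT_n\zeta_n .
\end{equation}

\smallbreak\noindent 3. \underline{The bootstrap.}
Suppose that for each $n\leq M$, up to the time $\min(t_*,t_{n-1})$,
\begin{equation}\label{boot}
\text{the layer $n$ is in place},\qquad\|\vartheta_n\|_2\leq n^{-Q/8},\qquad\|G_n\|\leq\zeta_n\omega .
\end{equation}
This is true for small $t_*>0$, by \eqref{data} and because $\omega(0+)=\infty$. It suffices to show that \eqref{boot} implies \eqref{ref1}--\eqref{ref3} and improves strictly on the same intervals.

We prove \eqref{ref1} by induction on $n$, starting from $S_{n_0}=0$. If $|S_m|\leq m^{-2}$, then Lemma \ref{l:app} and \eqref{interp} give $|\nabla\cK\Theta_m(0)|\leq Cm^{-2}$ and $\|\nabla\cK\Theta_m\|_\infty\leq C/m$. Since the times $t_m$ decrease, we get
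$$|S_n|\leq C\sum_{m<n}\frac{\gamma_m}{\gamma_n}m^{-2}\leq\frac C{n^2\log^3n}\leq n^{-2},$$
and likewise $\|\nabla\cK\Theta_{<n}\|_\infty\leq C/n$.

All parts of Lemma \ref{l:inter} now apply. Together with \eqref{U}, they show that $w=U-\cK\Theta_n-S_ny$ satisfies $\|w\|_{W^{1,\infty}(\Omega_n)}\leq n^{-Q+O(1)}\omega$, with an exponent $O(1)$ that does not involve $\sigma$. With Lemma \ref{l:app} and \eqref{interp}, this gives the first bound in \eqref{ref2}. Consequently the flow moves the points of $\Omega_n^0$ by at most $CT_n/n$, and its Jacobian matrix there is within $CT_n/n$ of the identity. So the layer stays in the interior of $\Omega_n$, and \eqref{data} gives the second bound in \eqref{ref2}.

Finally, $\partial_\tau\vartheta_n+U\cdot\nabla\vartheta_n=-v_n\cdot\nabla\Ts_n+h$, with $h=-w\cdot\nabla\Ts_n-\cR$. We fix $\sigma$ so that $\|h\|_2\leq\zeta_n\omega/n$. Lemma \ref{l:lin}, \eqref{data} and \eqref{LP} then yield
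$$\|\vartheta_n\|_2\leq CT_n^{N+4}\zeta_n,\qquad\|G_n\|\leq C\|h\|_2+Cn^{-1/4}\omega\|\vartheta_n\|_2\leq\tfrac12\zeta_n\omega .$$
This proves \eqref{ref3} and closes the bootstrap.
\end{proof}

\subsection{Propagation of the instability}

Fix a smooth symmetric function $\Theta^*$, supported in $\{|y'|\leq1,\ 1\leq|z|\leq H\}$, with $E(\Theta^*)=1$. We add to the data of Proposition \ref{p:ref} one more layer, namely $\Theta_{M+1}^0=\Theta^*$. Quantities related to this second solution carry a tilde, and $\delta$ denotes the difference with the reference solution. The matrices $S_n$ and the functions $\Ts_n$ are still those of the reference solution.

\begin{pro}\label{p:cascade}
For $n_0\leq n\leq M$, we have $\ \sup_{\tau\leq\tau_n}\|\delta\Theta_n(\tau)\|_2\geq n^{-Q/8}$.
\end{pro}

\begin{proof}
We argue by downward induction. Assume that $n=M$ or that the claim holds for $n+1$. Let $D(\tau)=\sup_{[0,\tau]}\|\delta\Theta_n\|_2$, and suppose for contradiction that $D(\tau_n)<n^{-Q/8}$. Unless otherwise stated, we work in the units of level $n$, with $\tau\leq\tau_n$.

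\smallbreak\noindent 1. \underline{The layers $m\leq n$ of the second solution stay in place.}
By \eqref{ref1} and \eqref{interp}, $\|\nabla\cK\wt\Theta_n\|_\infty\leq C/n$. As long as these layers are in place, Lemma \ref{l:inter}(i) gives $\|\nabla\cK\wt\Theta_{<n}\|_\infty\leq C\log^{-2}n$. Since $\tau_n=\Lambda\log n$, part (iii) of that lemma applies. Using the symmetry, we obtain for $|z|\geq1/4$
$$|\wt U(y)|\leq\lambda|y|,\qquad|\wt U_N(y)|\leq\lambda|z|,\qquad\text{where }\ \lambda=\frac{C\omega}{\log^2n}\ \text{ and }\ \int_0^{\tau_n}\lambda\leq\frac C{\log n}.$$
Along the trajectories of these layers, $y$ and $z$ thus change by a relative amount $O(1/\log n)$. By continuity, the layers stay in place up to $\tau_n$. The reference velocity satisfies the same bounds, and also $|\nabla U|\leq\lambda$ for $|y|\geq1/4$.

\smallbreak\noindent 2. \underline{The feedback of the larger layers.}
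Let $X$ and $\wt X$ be the two flows, and let
$$d(\tau)=\sup\bigl\{|\wt X(\tau,a)-X(\tau,a)|/|a|\ :\ a\in\supp\Theta_{<n}(0)\bigr\},$$
with $d=0$ if $n=n_0$. Such points $a$ satisfy $|a|\geq n^Q$, and both trajectories stay in $B(a,|a|/4)$. With $k(y,x)=K(y-x)-K(-x)$, we have
$$\cK\delta\Theta_{<n}(y)=\int\bigl(k(y,\wt X(a))-k(y,X(a))\bigr)\,\Theta_{<n}(0,a)\,da .$$
The difference of kernels is bounded by
$$Cd\,|y|\sum_{x\in\{X(a),\wt X(a)\}}\bigl(|y-x|^{1-N}+|x|^{1-N}\bigr).$$
For $|a|\leq8|y|$ this follows from \eqref{Kdiff}. For $|a|>8|y|$ it follows from $|\nabla_xk|\leq C|y||a|^{-N}$ on $B(a,|a|/4)$. Since the flows preserve measure, Lemma \ref{l:inter}(i) gives $|\cK\delta\Theta_{<n}(y)|\leq Cd|y|\log^{-2}n$.

For $|y|\geq n^Q/2$, the other terms of $\delta U$ are bounded by \eqref{far}, Lemma \ref{l:inter}(iii) and \eqref{U}. Their sum is at most
$$n^{O(1)}(D+\mu)|y|^{1-N}+2n^{-2NQ}\omega|y|\leq n^{-Q}(D+\mu)\,\omega|y| .$$
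Hence $d(\tau)\leq C\int_0^\tau\bigl(\lambda d+n^{-Q}(D+\mu)\omega\bigr)$. Gronwall's lemma gives $d\leq n^{1-Q}(D+\mu)$, and therefore
\begin{equation}\label{outer}
|\cK\delta\Theta_{<n}(y)|\leq n^{1-Q}(D+\mu)|y|\qquad\text{for all }y .
\end{equation}

\smallbreak\noindent 3. \underline{The signal sent by the layer $n+1$.}
Let $g=E(\wt\Theta_{n+1})-E(\Theta_{n+1})$, regarded as a function of the time $\tau$ of level $n$. We claim that
\begin{equation}\label{signal}
g(\tau)\geq n^{-Q/3}\,{\bf 1}_{\tau\geq1}-n^{O(1)}\bigl(n^{-Q/2}+D(\tau)\bigr).
\end{equation}
To prove this we pass to the units of level $n+1$, in which our time interval is $[0,T_{n+1}]$. There $\wt\Theta_{n+1}$ is supported in $B(0,n^6)$, and it is transported by $\cK\wt\Theta_{n+1}+S_{n+1}y+w$, with
$$w=(\cK\Theta_{<n+1}-S_{n+1}y)+\cK\delta\Theta_{<n+1}+\cK\wt\Theta_{>n+1}+\wt r_{n+1}.$$
The first and third terms are bounded by Lemma \ref{l:inter}(i) and (ii), and the last one by \eqref{U}. For the second term we use \eqref{outer} and the bound $|\cK\delta\Theta_n(y)|\leq n^{O(1)}D|y|$. The latter holds for $|y|\leq1/4$ at level $n$, because the layer $n$ is in place in both solutions. Altogether,
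$$|w|\leq n^{O(1)}(n^{-Q/2}+D)\,\omega\qquad\text{on }B(0,n^6).$$

Suppose that $n<M$. By \eqref{ref1} and \eqref{ref3}, Proposition \ref{p:energy} applies to $\wt\Theta_{n+1}$, with $\varepsilon\leq n^{O(1)}(n^{-Q/2}+D)\leq1$. By \eqref{ref3} again, we may replace $\Ts_{n+1}$ by $\Theta_{n+1}$ in its conclusion. We get
$$g\geq\frac1{4n}\sup\|\delta\Theta_{n+1}\|_2^2-n^{O(1)}(n^{-Q/2}+D),$$
where the supremum is over earlier times. If $\tau\geq1$, then $t\geq1/\gamma_n\geq t_{n+1}$, and the supremum is at least $(n+1)^{-Q/4}$ by the induction hypothesis. This proves \eqref{signal}.

If $n=M$, then $g(0)=1$ and, in the units of level $M+1$,
$$g'=\|\cK\wt\Theta_{M+1}\|^2+(S_{M+1})_{NN}\,g+\int\wt\Theta_{M+1}w_N .$$
So $g\geq\frac12-n^{O(1)}(n^{-Q/2}+D)$, and \eqref{signal} holds again.

\smallbreak\noindent 4. \underline{Amplification.}
We return to level $n$. Put
$$v=\cK\delta\Theta_n,\qquad g^+=\max\bigl(g,\,n^{-Q/3}{\bf 1}_{\tau\geq1}\bigr),\qquad F=\mu\,(g^++n^{-Q/3}\omega).$$
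By \eqref{outer}, \eqref{signal}, \eqref{U} and Lemma \ref{l:inter}(iii),
$$|\delta U-v-\mu g^+W|\leq n^{-Q/2+O(1)}(D+\mu)\,\omega\qquad\text{on }\Omega_n .$$
Now $\partial_\tau\delta\Theta_n+\wt U\cdot\nabla\delta\Theta_n=-v\cdot\nabla\Theta_n+h$, with $h=-(\delta U-v)\cdot\nabla\Theta_n$. By \eqref{ref2},
$$\|h-\mu g^+b_nW_N\|_2\leq n^{-1/4}(F+\omega D).$$
Moreover $|\wt U|\leq C\omega/n$ on $\Omega_n$, by \eqref{ref2}, \eqref{interp}, \eqref{outer}, \eqref{U} and Lemma \ref{l:inter}(iii). Lemma \ref{l:lin} therefore gives
\begin{gather}
\|\partial_\tau v-Av-\mu g^+\Phi\|\leq Cn^{-1/4}(F+\omega D),\label{a1}\\
D(\tau)\leq C\int_0^\tau\bigl(\|v\|+F+n^{-1/4}\omega D\bigr)\,ds .\label{a2}
\end{gather}
Define
$$\Gamma(\tau)=\int_0^\tau e^{(1+\kappa)(\tau-s)}F(s)\,ds,\qquad v^\circ(\tau)=\mu\int_0^\tau g^+(s)\,e^{(\tau-s)A}\Phi\,ds,\qquad Z=\sup_{(0,\tau_n]}\frac D\Gamma .$$
The number $Z$ is finite, since $D=O(\tau)$ near $0$. We have $v(0)=0$ and $A\leq1+\kappa$, and the function $e^{-(1+\kappa)\tau}\Gamma$ is nondecreasing. Hence \eqref{a1} implies
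$$\|v^\circ\|\leq C\Gamma,\qquad\|v-v^\circ\|\leq Cn^{-1/4}(1+\tau_nZ)\,\Gamma .$$
Inserting this in \eqref{a2}, and using $\int_0^\tau\Gamma\leq\Gamma(\tau)$, we find $Z\leq C(1+n^{-1/4}\tau_nZ)$. So $Z\leq C$.

For the lower bound we use the sign of $g^+$. Let $\Phi^+={\bf 1}_{(1-\kappa,\infty)}(A)\Phi$. By Lemma \ref{l:profile}, and since $e^{2\kappa\tau_n}=n^{1/8}$,
$$\langle e^{sA}\Phi,\Phi^+\rangle\geq c\,e^{(1-\kappa)s}\geq c\,n^{-1/8}e^{(1+\kappa)s}\qquad\text{for }0\leq s\leq\tau_n .$$
As $g^+\geq n^{-Q/3}$ on $[1,2]$, the term $\mu g^+$ in $F$ accounts for a fixed fraction of $\Gamma(\tau_n)$. Thus $\|v^\circ(\tau_n)\|\geq cn^{-1/8}\Gamma(\tau_n)$. Finally $\Gamma(\tau_n)\geq c\mu n^{-Q/3}n^\Lambda\geq cn^{2Q/3}$, so that
$$\|v(\tau_n)\|\geq\bigl(cn^{-1/8}-Cn^{-1/4}\log n\bigr)\Gamma(\tau_n)\geq1 .$$
This contradicts the bound $\|v\|\leq CD\leq Cn^{-Q/8}$ given by \eqref{trace}.
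\end{proof}

\subsection{End of the proof of Theorem \ref{th:non}}

For $s\in[0,1]$, let $(\theta^{M,s},u^{M,s})$ be the solution obtained by adding the layer $\Theta_{M+1}^0=s\Theta^*$ to the data of Proposition \ref{p:ref}.

\smallbreak\noindent 1. \underline{Convergence.}
Along a diagonal subsequence in $M$, each $\Theta_n^0$ converges in its finite dimensional space. By \eqref{Lp}, the initial temperatures then converge in every $L^p$ with $p<N$, uniformly in $s$, to a single function $\theta_0$. It is smooth away from the origin. If $n_0$ is large, it is supported in the unit ball and $\|\theta_0\|_{p_0}\leq\eta$.

By \eqref{ident}, the temperatures are bounded in $L^\infty(\R_+;L^p)$ for each $p<N$, and the velocities in $L^\infty_{loc}(L^2)\cap L^2_{loc}(H^1)$. We may take $\frac{2N}{N+2}<p\leq2$. The compactness argument of \cite[Section 2]{DP1} then shows that any sequence $(\theta^{M,s_M},u^{M,s_M})$ has a subsequence converging to a global finite energy solution with data $(\theta_0,0)$. On $[0,1]$ the velocities satisfy the bounds of Lemma \ref{l:inertia}, and their time derivatives are bounded in a negative Sobolev space. They therefore converge locally uniformly on $[0,1]\times\R^N$. We fix a subsequence along which $u^{M,0}$ and $u^{M,1}$ converge, and we call the limits $u^0$ and $u^1$.

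\smallbreak\noindent 2. \underline{The limits are distinct.}
We have $\|\delta\Theta_n(\tau)\|_2\leq\int_0^\tau\|\delta U\cdot\nabla\Theta_n\|_2$, and $\nabla\Theta_n$ is bounded by $C$ and supported in $\Omega_n$. Proposition \ref{p:cascade} thus gives
$$\|u^{M,1}-u^{M,0}\|_{L^\infty([0,t_n]\times B(0,1))}\geq c_n>0,$$
with $c_n$ independent of $M\geq n$. Since $t_n\to0$, the fields $u^0$ and $u^1$ differ on every interval $[0,t]$.

Let $0<\alpha<c_{n_0}$. By continuity in $s$, there is $s_M$ such that $u^{M,s_M}$ is at distance $\alpha$ from $u^{M,0}$ in $L^\infty([0,1]\times B(0,1))$. Any limit of this sequence is at distance $\alpha$ from $u^0$. Different values of $\alpha$ give different solutions.

\smallbreak\noindent 3. \underline{Properties of the limits.}
Let $2\leq q<\infty$. Choose $1<p<N$ with $0\leq\frac1p-\frac1q<\frac1N$. Duhamel's formula and the bound $\|u\|_\infty\leq1$ give, for the smooth solutions and $t\leq1$,
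$$\|\nabla u(t)\|_q\leq C_q\|\theta(0)\|_p+C_q\int_0^t(t-s)^{-1/2}\|\nabla u(s)\|_q\,ds .$$
So the limits belong to $L^\infty(0,1;W^{1,q})$. We may then test the velocity equation with $u$, and $\theta$ is a renormalized solution by \cite{DL}. This proves \eqref{ident} on $[0,1]$. The bound in $L^{N,\infty}$ follows from \eqref{lorentz}. \qed

\section{Uniqueness beyond $L^2$ in dimension two}

We now prove Theorem \ref{th:uni}. Existence is obtained as in \cite[Section 2]{DP1}, by estimating separately the transported $L^{3/2}$ and $L^2$ parts of $\theta_0$. For uniqueness we adapt the method of V. Yudovich \cite{Y}, which is also behind the result of \cite{I}. We work on a fixed interval $[0,T]$. We denote by $\Delta_j$, $j\geq-1$, the nonhomogeneous Littlewood--Paley blocks, and by $\gamma\geq1$ an integrable function of time that may change from line to line.

\smallbreak\noindent 1. \underline{Regularity of an arbitrary solution.}
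Let $v=\int_0^te^{(t-s)\Delta}\cP(\theta e_2)\,ds$. The heat kernel bounds give $v\in L^\infty(L^2\cap L^\infty)$ and $\nabla v\in L^\infty(L^2\cap L^4)$. So $w=u-v$ is a finite energy solution of the Navier--Stokes equations with force $-v\cdot\nabla u-w\cdot\nabla v\in L^1(L^2)$. For such a solution, the sequence $2^{2j}\|\Delta_jw\|_{L^1(L^2)}$ is in $\ell^2$. This is due to J.-Y. Chemin and N. Lerner \cite{CL}; see the proof of \cite[Lemma 6.1]{DP1} for the case of a force in $L^1(L^2)$. Hence
$$\sum_j(j+2)^{-1}2^{2j}\|\Delta_jw\|_2\leq\gamma .$$
In particular $u\in L^1(W^{1,3}\cap L^\infty)$. By \cite{DL}, $\theta$ is transported by the measure preserving flow $X$ of $u$, so $\theta(t)$ satisfies \eqref{yud}. The Hardy--Littlewood rearrangement inequality gives $\|\Delta_j\theta\|_\infty\leq C2^j\Psi(j+1)$, and so $\|\Delta_jv\|_\infty\leq C2^{-j}\Psi(j+1)$.

For an integer $q\geq6$, let $J_q=\sum_{j\leq2q}\Delta_j$. Since $\Psi$ grows at most polynomially, we have proved that
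\begin{equation}\label{mod}
\|\nabla J_qu\|_\infty\leq\gamma\,q\Psi(q),\qquad\|u-J_qu\|_\infty\leq\gamma\,2^{-q},
\end{equation}
with $\gamma$ independent of $q$.

\smallbreak\noindent 2. \underline{The difference of the temperatures.}
Consider two solutions with the same data, and let $d=\|X_1-X_2\|_\infty$. Let $\frac1p=\frac12+\frac1q$. Then $\theta_0$ is the sum of a fixed $L^2$ function and of a function whose $L^p$ norm is at most
$$C\Bigl(\int_0^\infty e^{-ps/q}\Psi(s)^p\,ds\Bigr)^{1/p}\leq C\sqrt q\,\Psi(q).$$
If $\|\phi\|_{H^1}\leq1$, Bernstein's inequality gives $\|\nabla J_q\phi\|_{L^2\cap L^{p'}}\leq C$ and $\|\phi-J_q\phi\|_{L^2\cap L^3}\leq C2^{-q}$. We apply to $\varphi=J_q\phi$ the classical inequality
$$|\varphi(x)-\varphi(y)|\leq C|x-y|\bigl(\mathcal M\nabla\varphi(x)+\mathcal M\nabla\varphi(y)\bigr),$$
where $\mathcal M$ is the maximal function. Since $\int\delta\theta\,\phi=\int\theta_0\,(\phi\circ X_1-\phi\circ X_2)$, we get
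$$\|\delta\theta\|_{H^{-1}}\leq C\sqrt q\,\Psi(q)\,(d+2^{-q}).$$

\smallbreak\noindent 3. \underline{Conclusion.}
The two-dimensional energy estimate for $\delta u$, the bounds \eqref{mod}, and the inequality $\|J_q\delta u\|_\infty\leq C\sqrt q\|\delta u\|_{H^1}$ give
$$\frac d{dt}\|\delta u\|_2^2+\|\delta u\|_{H^1}^2\leq\gamma\|\delta u\|_2^2+C\|\delta\theta\|_{H^{-1}}^2,\qquad
d'\leq\gamma\,q\Psi(q)(d+2^{-q})+C\sqrt q\,\|\delta u\|_{H^1}.$$
By Young's inequality, $Y=d^2+4^{-q}+\|\delta u\|_2^2/\Psi(q)$ satisfies $Y'\leq C\gamma\,q\Psi(q)Y$.

Suppose that $d^2+\|\delta u\|_2^2$ does not vanish identically. For large $q$, let $s_q$ be the first time at which it equals $4^{-q}$. Then
$$2^{-q}\leq2\Psi(q)\,4^{-q}\exp\Bigl(Cq\Psi(q)\int_{s_q}^{s_{q/2}}\gamma\Bigr),\qquad\text{so that}\qquad\int_{s_q}^{s_{q/2}}\gamma\geq\frac c{\Psi(q)}.$$
We sum over $q=2^k$. The assumption on $\Psi$ means that $\sum_k1/\Psi(2^k)=\infty$, and this contradicts $\gamma\in L^1$. \qed

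\section{Some further remarks}

\subsection{The Stokes--transport system}
Propositions \ref{p:ref} and \ref{p:cascade} use the velocity equation only through the decomposition $u=\cK\theta+r$. They apply in particular when $r=0$. The three-dimensional Stokes--transport system therefore has several solutions for some compactly supported, sign-changing density in $\bigcap_{p<3}L^p$. This should be compared with the uniqueness results of \cite{MS,I} at the exponent $3$.

\subsection{What is left open}
The Lebesgue exponent is now determined, but the finer threshold is not. In dimension two, the datum of Theorem \ref{th:non} satisfies $\theta_0^*(s)\leq s^{-1/2-o(1)}$, and we do not know whether the condition on $\Psi$ in Theorem \ref{th:uni} is necessary. Also, our construction uses oddness in $x_N$, so it does not cover temperatures of one sign.

\section{Appendix}

We prove Lemma \ref{l:profile}. For an even, bounded and compactly supported function $\beta(z)$, let $A[\beta]v=\cK(\beta v_N)$. Since $|v_N(y',z)|^2\leq|z|\int|\partial_zv_N|^2dz$, we have
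\begin{equation}\label{Abeta}
\|A[\beta]\|\leq\int|z|\,|\beta(z)|\,dz .
\end{equation}
Take the Fourier transform in $y'$, and let $k=|\xi'|$ and $L_k=k(k^2-\partial_z^2)^{-1}$. The map $\vartheta\mapsto(\cK\vartheta)_N$ has symbol $|\xi'|^2/|\xi|^4$, so it becomes $L_k^2$. It follows that $\cK\vartheta\mapsto L_k\widehat\vartheta$ is an isometry, up to a constant factor. On the closure of the range of $\cK$, it turns $A[\beta]$ into the direct integral of the compact self-adjoint operators $L_k\beta L_k$, acting on odd functions in $L^2(\R)$. On the orthogonal complement, $A[\beta]=0$.

The kernel of $L_k^2$ is $\frac1{4k}(1+k|z|)e^{-k|z|}$. So the transform of $W_N$ is $w_k(z)=\frac k4ze^{-k|z|}$, and the vector $\cK(\beta W_N)$ corresponds to $L_k(\beta w_k)$.

Let $J=(1-\kappa,\infty)$. We shall use the following standard fact three times. If uniformly bounded self-adjoint operators converge strongly and vectors converge in norm, then their spectral measures converge weakly. The mass of the open set $J$ is then lower semicontinuous.

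\smallbreak\noindent 1. \underline{A nonnegative weight.}
Fix an even function $\beta\geq0$ in $C_c^\infty(\{1<|z|<2\})$, normalized by $\|A[\beta]\|=1$. For some $k_0>0$, the largest eigenvalue of $L_{k_0}\beta L_{k_0}$ lies in $J$. Identify odd functions with functions on $(0,\infty)$. There $L_{k_0}$ has a positive kernel, so this eigenvalue has a nonnegative eigenfunction, and $L_{k_0}(\beta w_{k_0})$ is positive. Hence the spectral measure of $L_{k_0}(\beta w_{k_0})$ gives positive mass to $J$.

\smallbreak\noindent 2. \underline{The moment conditions.}
For large $d$, let $\beta_d(z)=\beta(|z|-d){\bf 1}_{|z|>d}$ and
$$b=\beta-(1+a)\beta_d+a\beta_{d^3}.$$
Then $\int b=0$. We choose $a$ so that $\int z^2b=0$, which gives $0<a\leq Cd^{-4}$. The function $f=-\int_0^zb$ is odd, belongs to $C_c^\infty(\{1<|z|<H\})$ with $H=d^3+2$, and satisfies $\int zf=0$. Since $b_n\leq\beta+a\beta_{d^3}$, \eqref{Abeta} gives $A\leq1+C/d\leq1+\kappa$ for every $n$, provided $d$ is large.

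As $d\to\infty$, the operators $L_{k_0}bL_{k_0}$ remain bounded and converge strongly to $L_{k_0}\beta L_{k_0}$, and $L_{k_0}(bw_{k_0})$ converges to $L_{k_0}(\beta w_{k_0})$. We fix $d$ so large that the spectral measure of $L_kbL_k$ at the vector $L_k(bw_k)$ gives positive mass to $J$ for $k=k_0$. By continuity, this remains true for $k$ near $k_0$. Integrating in $\xi'$, we obtain
$${\bf 1}_J(A[b])\,\cK(bW_N)\neq0 .$$

\smallbreak\noindent 3. \underline{The horizontal cut-off.}
We have $bW_N\in L^2$. As $n\to\infty$, dominated convergence and \eqref{trace} show that $A\to A[b]$ strongly and that $\Phi\to\cK(bW_N)$. Therefore $\liminf_n\|{\bf 1}_J(A)\Phi\|>0$. \qed

\end{document}
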